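\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tv}{TV}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\s}{\sigma}
\newcommand{\Lb}{\bar L}
\newcommand{\EE}{\mathcal E}
\newcommand{\JJ}{\mathcal J}
\newcommand{\DT}{\Delta t}

\begin{document}

\title[Relaxation to Schwarzschild for a perfect fluid]
{Relaxation to Schwarzschild for a self-gravitating perfect fluid with large data and shock waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spherically symmetric Einstein--Euler system with pressure $p=K\rho$, $0<K<1$, outside a marginally trapped sphere. For asymptotically flat data of any size, we prove that every global entropy solution converges to a Schwarzschild metric at a polynomial rate, and that the fluid decays uniformly up to the horizon. Such solutions are constructed by front tracking for $BV$ data with density positive on an interval. For data with bounded support, the mass that avoids the black hole is entirely radiated through null infinity if $K>1/5$, while none of it is radiated if $K\le1/5$.
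\end{abstract}

\maketitle

\section{Introduction}

An isolated system that contains a black hole is expected to settle down to a stationary state. Near the Schwarzschild metric, this is known for the vacuum equations~\cite{DHRT} and, in spherical symmetry, for several matter models; cf. Refs.~\cite{VR,Tr} and the discussion in Ref.~\cite{Eo}. For large data, the model case is the spherically symmetric scalar field, treated by Christodoulou~\cite{Ch} and by Dafermos and Rodnianski~\cite{DR1}. The answer depends on the matter, since collisionless particles can form static shells around a black hole~\cite{An}.

In this article we determine the final state for a \emph{perfect fluid},
\begin{equation}\label{EE}
R_{\alpha\beta}-\tfrac12Rg_{\alpha\beta}=8\pi T_{\alpha\beta},\qquad
T_{\alpha\beta}=(\rho+p)u_\alpha u_\beta+p\,g_{\alpha\beta},\qquad p=K\rho,
\end{equation}
with $0<K<1$. Shocks form in the fluid, so one has to work with weak solutions. Moreover, the Euler equations are homogeneous in $\rho$. Hence even a small perturbation of the Schwarzschild metric leads to a large data problem for the fluid.

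Weak solutions with large $BV$ data in flat space were obtained by Smoller and Temple~\cite{ST}, following Nishida~\cite{Ni}. For the coupled system in spherical symmetry, Groah and Temple~\cite{GT} proved local existence, and Burtscher and LeFloch~\cite{BL} followed a class of solutions until a trapped sphere appears. Test fluids on a fixed Schwarzschild background are studied in Refs.~\cite{LX,LMW}, and spacetimes with torus symmetry in Ref.~\cite{LL}. Dafermos~\cite{Da} described the causal structure of spherically symmetric spacetimes with a trapped sphere, assuming an extension principle, and bounded the horizon radius by twice the final Bondi mass. None of these works gives convergence to a final state for~\eqref{EE}. To our knowledge this was open even for small data.

We use the Eddington--Finkelstein coordinates of Ref.~\cite{BL},
\[
g=-ab^2dv^2+2b\,dv\,dr+r^2d\Omega^2,\qquad a=1-\frac{2m}r,
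\]
where $m$ is the Hawking mass. The ingoing and outgoing null vectors and the fluid velocity are
\[
L=-\partial_r,\qquad \Lb=\frac2b\,\partial_v+a\,\partial_r,\qquad u=\tfrac12\big(e^{\phi}\Lb+e^{-\phi}L\big).
\]
We introduce the constants
\[
\nu=\frac{1-K}{1+K},\quad \lambda=1-\nu,\quad \gamma=\frac{4K}{1-K},\quad
\mu=\frac{1+K}{2\sqrt K},\quad \om=\frac{1-\sqrt K}{1+\sqrt K},
\]
and the variables
\[
N=4\pi(1+K)r^2\rho,\qquad P=Ne^{2\phi},\qquad Q=Ne^{-2\phi},\qquad Z=\nu N.
\]
Thus $P,Q,Z$ are $4\pi r^2$ times $T(L,L)$, $T(\Lb,\Lb)$, $T(L,\Lb)$.

Our time function is $t=v-r$. On $\{t=0,\ r\ge r_0\}$, with $r_0>0$, we fix the gauge $b=1$ and prescribe data with
\begin{equation}\label{size}
0\le\rho_0\le Cr^{-q}\quad\text{for some }q>3,\qquad |\phi_0|\le C.
\end{equation}
The initial mass function solves the constraint
\begin{equation}\label{constraint}
m_0'=\tfrac14\big(Q+2Z+a(2-a)P\big),\qquad m_0(r_0)=r_0/2,
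\end{equation}
so that the sphere $r=r_0$ is marginally trapped. Since $a(2-a)\le1$, and $m_0'\ge0$ when $0\le a\le 1$, the solution is global and bounded. Replacing $r_0$ by the last zero of $a$, we assume that $a>0$ initially for $r>r_0$. The total mass is $M=m_0(\infty)$.

\begin{definition}\label{def}
An entropy solution on a time interval starting at $0$ consists of a nondecreasing function $r_H$, with $r_H(0)=r_0$, and of functions $a,b,\rho,\phi$ on the exterior region $\EE=\{r>r_H(t)\}$, such that:
\begin{itemize}
\item[(a)] on bounded subsets of $\EE$, $a$ and $\ln b$ are Lipschitz continuous and $\rho e^{2\mu|\phi|}$ is nonnegative and bounded;
\item[(b)] $a>0$ in $\EE$, and $a=0$ at $r=r_H(t)$;
\item[(c)] $a,b,P,Q$ attain their initial values in $L^1_{loc}$;
\item[(d)] system~\eqref{EE}, written as \eqref{A}--\eqref{E}, and the entropy inequalities~\eqref{entropy} hold in the sense of distributions.
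\end{itemize}
\end{definition}

Our first result provides the solutions whose behavior we want to study.

\begin{theorem}\label{Th1}
Assume \eqref{size}, \eqref{constraint}. Suppose that $\rho_0$ vanishes outside a closed interval $I_0$, bounded or not, and that $\ln\rho_0$ and $\phi_0$ have bounded variation on bounded subsets of $I_0$. Then there is an entropy solution for all $t\ge0$, and $P,Q$ have locally bounded variation on each time slice.
\end{theorem}

We now state the main result. Let $\EE_v$ denote the section of $\EE$ at advanced time $v$. Set $\delta_*=\gamma$ if $\rho_0$ has bounded support, and $\delta_*=\min\{\gamma/2,q-3\}$ otherwise.

\begin{theorem}\label{Th2}
For every global entropy solution with data \eqref{size}, \eqref{constraint} there is $M_\infty\in[r_0/2,M]$ with the following properties.
\begin{itemize}
\item[(a)] For all $\delta<\delta_*$ and $R>2M$ there is $C$ such that
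\begin{gather}
|m(v,r)-M_\infty|+\Big|\frac{b(v,r)}{b(v,R)}-1\Big|\le Cv^{-\delta}
\quad\text{in }\EE\cap\{r\le R\le v\},\label{rate1}\\
\int_{\EE_v}\rho\,r^2dr\le Cv^{-\delta}\quad\text{for a.e. }v.\label{rate2}
\end{gather}
In particular $r_H(t)=2M_\infty+O(t^{-\delta})$.
\item[(b)] As $v\to\infty$, $a-(1-2M_\infty/r)\to0$ and $b\to1$, uniformly on $\EE_v$.
\item[(c)] There is $\delta'>0$, depending only on $K$, such that $\rho e^{2\mu|\phi|}\le Cv^{-\delta'}$ a.e. in $\EE$.
\end{itemize}
\end{theorem}

Since $\mu>1$, part (c) controls every null component of $T$. It remains to find out where the mass $M-M_\infty$ goes. Recall that the \emph{Bondi mass} of an outgoing null cone that reaches $r=\infty$ is the limit of $m$ along it.

\begin{theorem}\label{Th3}
In Theorem~\ref{Th2}, let $\rho_0$ have bounded support. If $K>1/5$, the Bondi mass decreases to $M_\infty$ as the cone moves to the future. If $K\le1/5$, every such cone has Bondi mass $M$.
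\end{theorem}

\begin{remark}\label{rem}
For every $K$ there are data of bounded support with $M_\infty<M$. If $K>1/5$, the integral in~\eqref{rate2} is then at least a positive multiple of $v^{-\gamma}$ for large $v$, so the exponent $\gamma$ is optimal there. See Subsection~\ref{S5.3}.
\end{remark}

The threshold $K=1/5$ corresponds to $\gamma=1$. Heuristically, an escaping shell has Lorentz factor of order $r^{\gamma/2}$, as in the fireball models with $K=1/3$~\cite{PSN}. It keeps up with a light ray exactly when $r^{-\gamma}$ is integrable.

The scheme used for Theorem~\ref{Th1} borrows from the work of Amadori and Christoforou~\cite{AC} on an isothermal flocking model. They use front tracking with fractional steps and an absorbing boundary. They control the reflected waves by a total variation weighted by generation order, which builds on Refs.~\cite{AG,ACo,ABCD}. Here the trapped sphere is the absorbing boundary. Their functional carries over, and its base can now be chosen independently of the data, because relativistic reflection coefficients never exceed $\om^2$.

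The last step of Ref.~\cite{AC} uses that each generation leaves the domain in a fixed time. This is not available here, since sound waves can hover at a sonic radius. We obtain decay from a weighted current which can only flow out through the horizon and has negative divergence for data of any size. Its design is suggested by the Morawetz, red-shift and $r$-weighted estimates for waves~\cite{DR2,DR3}. The pointwise bounds use Lax's exponential entropies~\cite{Lax} and invariant regions that depend on the point, an idea used by Tsuge~\cite{Ts} for the classical Euler equations.

We do not address uniqueness, the formation of the black hole, or its interior. The rates in \eqref{rate1} and (c) are not claimed to be optimal.

The paper is organized as follows. Section~\ref{S2} presents the equations, their wave curves and their entropies. Section~\ref{S3} contains the front tracking scheme. In Section~\ref{S4} we derive a priori estimates and prove Theorem~\ref{Th1}. Section~\ref{S5} proves Theorems~\ref{Th2} and~\ref{Th3}. Two technical lemmas are proved in the Appendix.

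\section{Set Up of the Problem}\label{S2}

We will use the identities
\[
\gamma=\frac{2\lambda}\nu=\lambda\Big(\om+\frac1\om\Big),\qquad
\frac{\mu-1}{\mu+1}=\om^2,\qquad \frac{\mu-1}\mu=\om\nu,\qquad \mu\lambda=\sqrt K.
\]
Subscripts $v,r$ denote derivatives in the coordinates $(v,r)$.

\subsection{The equations}
A \emph{current} is a pair $\JJ=(A,B)$, standing for the vector $A\Lb+BL$. We set
\[
\Div\JJ=(2A)_v+\big(b(aA-B)\big)_r .
\]
In the coordinates $(t,r)$ this is a divergence with density and flux
\[
U=(2-ab)A+bB,\qquad F=b(aA-B).
\]
For Lipschitz $f$ one has $\Div(f\JJ)=f\Div\JJ+b(A\Lb f+BLf)$.

In our notation, the Einstein--Euler equations of Ref.~\cite{BL}, Sects.~2--3, read
\begin{align}
&\Div(P,Z)=\frac br\big(2\lambda N-(1-a)P\big),\label{A}\\
&\Div(Z,Q)=\frac br\big((1-a)Z+PQ-Z^2-2\lambda aN\big),\label{B}\\
&m_r=\tfrac12(Z+aP),\qquad b_r=bP/r,\label{C}\\
&m_v=\tfrac14b\,(Q-a^2P),\label{D}\\
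&\Gamma_r=\frac{b}{r^2}(N-1+a),\qquad
\Gamma:=\frac{b_v}b+\frac b{2r}(1-a+aP-Z).\label{E}
\end{align}
Note that \eqref{C} gives $(ab)_r=b(1-a-Z)/r$. As in Ref.~\cite{BL}, it is enough to solve the first three lines.

\begin{lemma}\label{lem:constraint}
Let $a,\ln b,P,Q$ be bounded on bounded subsets of $\{0<t<T,\ r>\varrho(t)\}$, where $\varrho\ge r_0$ is nondecreasing. Suppose that they solve \eqref{A}--\eqref{C} and attain the data \eqref{size}, \eqref{constraint} in $L^1_{loc}$. Then $a,\ln b$ are Lipschitz on bounded sets and \eqref{D}, \eqref{E} hold. Moreover
\begin{equation}\label{Gamma}
\Gamma(v,r)=O(v^{-2})+\int_r^v\frac{b\,(1-a-N)}{x^2}\,dx,
\end{equation}
where the first term depends only on $v$ and on the data.
\end{lemma}
The proof is given in Appendix~\ref{app1}.

\subsection{Characteristic curves and the Riemann problem}\label{S2.2}
Let
\[
h=\frac{\ln N}{2\mu},\qquad s=h+\phi,\qquad \s=h-\phi,\qquad \theta=e^{-2\phi}=e^{\s-s}.
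\]
For smooth solutions of \eqref{C}, equations \eqref{A}, \eqref{B} become
\begin{equation}\label{char}
\begin{aligned}
r(\Lb+\om\theta L)s&=g_1:=-(1-a-Z)-\om\theta P+\lambda(\om a+\theta),\\
r(\om\Lb+\theta L)\s&=g_2:=\om(1-a-Z)+\theta P-\lambda(a+\om\theta).
\end{aligned}
\end{equation}
The homogeneous system $\Lb P+LZ=0=\Lb Z+LQ$ is the one of Ref.~\cite{ST}. We recall its wave curves.

Consider a front tangent to $\Lb+\tau L$, and call $\tau=e^{-2\psi}$ its \emph{slope}. Jumps $[\,\cdot\,]$ are taken in the direction of increasing $r$, from the state $-$ to the state $+$. The Rankine--Hugoniot conditions are $\tau[P]=[Z]$ and $\tau[Z]=[Q]$. They say that $N\sinh2(\phi-\psi)$ and $N(\cosh2(\phi-\psi)-\nu)$ are continuous, and they give
\begin{equation}\label{RH}
\mu|\sinh[\phi]|=|\sinh(\mu[h])|,\qquad \tanh(\phi_--\psi)\tanh(\phi_+-\psi)=K.
\end{equation}
Admissible shocks have $[\phi]<0$. By the second identity, $\psi<\phi_\pm$ for a $1$-shock and $\psi>\phi_\pm$ for a $2$-shock. It also shows that $\tau$ increases with the strength when the left state is fixed.

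A wave of size $\eps$ has $([h],[\phi])=(-\eps,H(\eps))$ in the first family and $([h],[\phi])=(\eps,H(\eps))$ in the second, where
\[
H(\eps)=\begin{cases}\eps,&\eps\ge0\quad\text{(rarefaction)},\\
\operatorname{arsinh}(\mu^{-1}\sinh\mu\eps),&\eps<0\quad\text{(shock)}.\end{cases}
\]
The function $H$ is concave, with $1\le H'\le\mu$ and $H(\eps)\le\eps$. The Riemann problem is solved by
\begin{equation}\label{RP}
\eps_2-\eps_1=[h],\qquad H(\eps_1)+H(\eps_2)=[\phi].
\end{equation}
Hence $\eps_1,\eps_2$ are globally Lipschitz functions of $([s],[\s])$, and waves of different families cross without changing size. The middle state satisfies
\begin{equation}\label{invariant}
s\le s_-,\qquad \s\le\s_+ .
\end{equation}

\subsection{Entropies}
Let the exponents $k,l$ satisfy
\begin{equation}\label{kl}
k>1,\qquad l>0,\qquad l(k-1)=\om^2k(l+1),\qquad k+l\ge2\mu .
\end{equation}
Set
\[
A=e^{ks+l\s},\qquad B=\beta\theta A,\qquad \beta=\frac{\om k}{k-1}=\frac l{\om(l+1)},
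\]
with $A=B=0$ in vacuum. Then $B_s=\om\theta A_s$ and $\om B_\s=\theta A_\s$, so $(A,B)$ is an entropy pair of the homogeneous system. The entropy inequalities in Definition~\ref{def} are
\begin{equation}\label{entropy}
\Div(A,B)\le\frac br\Big(\big(kg_1+\om^{-1}lg_2+1-a-Z\big)A-PB\Big)
\end{equation}
for all such $k,l$. Smooth solutions satisfy them with equality, by \eqref{char}. The choices $(k,l)=(\mu+1,\mu-1)$ and $(\mu,\mu)$, with equality, give \eqref{A} and \eqref{B}.

\begin{lemma}\label{lem:entropy}
Across every admissible shock, $\tau[A]-[B]\le0$.
\end{lemma}
\begin{proof}
Up to a constant factor, $A=P^xZ^y$ with $x=(k-l)/2$ and $x+y=z:=(k+l)/2\mu$. The equation in \eqref{kl} reads $x(x-1)=\mu^2z(z-1)$. If $z=1$, then $A$ is linear. If $z>1$, then $x>z$ or $x<0$, so $xy<0$. In both cases $A$ is a convex function of $W=(P,Z)$. Along a shock curve with fixed left state, the Rankine--Hugoniot conditions give Lax's identity
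\[
(\tau[A]-[B])'=\tau'\big([A]-\nabla A(W_+)\cdot[W]\big).
\]
The right side is nonpositive, since $\tau'\ge0$.
\end{proof}

\section{Local existence of weak solutions}\label{S3}

We represent vacuum by allowing $s$ or $\s$ to equal $-\infty$. Let $\Var^-$ and $\Var^+$ denote negative and positive variation. For a function $f$ that may equal $-\infty$, they mean the supremum over $j$ of the variations of $\max\{f,-j\}$.

\begin{proposition}\label{prop:local}
For each $\Theta\ge1$ there is $T_0=T_0(\Theta,K,r_0)>0$ with the following property. Let $r_1\ge r_0$, and let data on $(r_1,\infty)$ satisfy
\[
s,\s\le\Theta,\qquad 0\le a\le1,\qquad \Theta^{-1}\le b\le1.
\]
Assume that, on bounded intervals, $a,b$ are Lipschitz and $\Var^-s+\Var^+\s$ is finite. Then \eqref{A}--\eqref{C} has a solution on $[0,T_0]\times(r_1,\infty)$ that satisfies \eqref{entropy}. The functions $e^s,e^\s,a,\ln b$ are bounded, and continuous in $t$ with values in $L^1_{loc}$. On bounded intervals, $\Var^-s+\Var^+\s$ is bounded uniformly in $t$.
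\end{proposition}

\subsection{Approximate solutions}
Let $Y=(s,\s,a,b)$ and $d=\Lb t=2/b-a$, and note that $Lt=1$. In the coordinates $(t,r)$, the source term of \eqref{char}, \eqref{C} is
\[
\mathcal G(r,Y)=\frac1r\Big(\frac{g_1}{d+\om\theta},\ \frac{g_2}{\om d+\theta},\ Z+aP+a-1,\ -bP\Big).
\]
We work in the set
\[
\mathcal K=\big\{s,\s\le\Theta+1,\ \ -\tfrac14\le a\le\tfrac54,\ \ (2\Theta)^{-1}\le b\le1\big\}.
\]
There $d\ge3/4$. Hence $\mathcal G$ is bounded, and it is a Lipschitz function of $1/r$, $a$, $b$, $P$, $Z$ and $\tanh\phi$. A front of slope $\tau$ has speed $dr/dt=(a-\tau)/(d+\tau)$, which is bounded and larger than $-1$.

\smallskip\noindent\textbf{Step 1.}
For $n\in\mathbb N$ let $\DT=T_0/n$. Replace $s,\s$ by $\max\{s,-n\}$, $\max\{\s,-n\}$. Sample $Y$ and the function $r$ on a grid of mesh $1/n$, and keep them constant for $r>n$. Let $r^n$ be the resulting approximation of $r$.

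\smallskip\noindent\textbf{Step 2.}
In each strip $i\DT\le t<(i+1)\DT$, transport $a,b$ as functions of $v$. At the start of the strip, solve \eqref{RP} at every jump of $(s,\s)$ and give all waves generation $1$. Let $\mathcal L$ be their total strength. Choose $\eta\in(0,1]$ and an integer $\bar g\ge1$ such that
\begin{equation}\label{param}
\eta\mathcal L\le n^{-1},\qquad \om^{\bar g-1}\mathcal L\le n^{-2}.
\end{equation}
Shocks travel with their exact slope. Each new rarefaction is split into fronts of size at most $\eta$, which travel with the characteristic slope of their right state. Fronts are kept in an ordered list. Whenever two neighbors have the same position and the left one is faster, they interact as follows.
\begin{itemize}
\item[(i)] Fronts of different families exchange places, keeping their sizes and generations.
\item[(ii)] Two fronts of one family, with generations $g'\le g''$, are replaced by the solution of \eqref{RP}. The wave of that family has generation $g'$. The reflected wave has generation $g''+1$.
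\item[(iii)] A wave of generation $\bar g+1$ is declared \emph{non-physical}, in the sense of Ref.~\cite{Br}, and travels along $L$. It exchanges places with any front it meets, and both keep their jumps $([s],[\s])$.
\end{itemize}
Multiple collisions are resolved as successive binary ones, so states of zero width are allowed. The boundary is absorbing, as in Ref.~\cite{AC}: a front that reaches $r=r_1$ is removed, and nothing is emitted.

\smallskip\noindent\textbf{Step 3.}
At the end of the strip, insert the jumps of $a,b,r^n$ into the list. Then replace every state $Y$ by $Y+\DT\,\mathcal G(r^n,Y)$.

\smallskip
Each strip contains finitely many interactions. Indeed, an interaction (ii) ends one front of generation $g''\le\bar g$ and creates finitely many of generation $g''+1$. The other incoming front continues and needs no splitting, by Lemma~\ref{lem:inter} below. Induction on $g''$ shows that (ii) occurs finitely often. In between, each pair of fronts exchanges places at most once, because a $1$-front is slower than a $2$-front adjacent to it on the right.

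\subsection{A weighted functional}
For $\xi\ge1$ write $|\eps|_\xi=\eps$ if $\eps\ge0$, and $|\eps|_\xi=\xi|\eps|$ if $\eps<0$.

\begin{lemma}\label{lem:inter}
Let two waves of one family, with sizes $\alpha,\alpha'$ not both positive, produce a wave $\eps$ of that family and a reflected wave $e$. Then $\eps\le\max\{\alpha,\alpha'\}$ and $|e|\le\om^2\min\{|\alpha|,|\alpha'|\}$. For $1\le\xi\le1/\om$,
\begin{equation}\label{inter}
|\eps|_\xi+\xi|e|_\xi\le|\alpha|_\xi+|\alpha'|_\xi,\qquad
\xi|e|_\xi\le\min\{|\alpha|,|\alpha'|\}.
\end{equation}
\end{lemma}
The proof is given in Appendix~\ref{app2}. Within a strip, consider the functional of Ref.~\cite{AC},
\[
V_\xi=\sum\xi^{g}\,|\eps|_\xi ,
\]
where $g$ is the generation. The sum runs over all fronts, including those absorbed during the strip. Only interactions (ii) can change $V_\xi$. If $\alpha'$ has the larger generation $g''$, the change is
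\[
\xi^{g'}\big(|\eps|_\xi+\xi|e|_\xi-|\alpha|_\xi-|\alpha'|_\xi\big)
+(\xi^{g''}-\xi^{g'})\big(\xi|e|_\xi-|\alpha'|_\xi\big)\le0 .
\]
With $\xi=1$, the total strength stays below $\mathcal L$. With $\xi=1/\om$ we get $V_\xi\le\xi^2\mathcal L$, and then \eqref{param} gives
\begin{equation}\label{NP}
\sum_{\text{non-physical}}|\eps|\le n^{-2}.
\end{equation}

We can now bound the states. Subtract from $s$ the sum of $|[s]|$ over the non-physical fronts to the left, absorbed ones included. By \eqref{invariant}, the maximum of the result does not increase under (i) or (ii). At an exchange (iii), its new middle value is at most its value on the left. The same argument applies to $\s$. By \eqref{NP}, the maxima of $s,\s$ therefore grow by at most $Cn^{-2}$ in a strip. Step 3 changes $Y$ by at most $C\DT$ and does not increase $b$. Thus $Y$ stays in $\mathcal K$ if $T_0$ is small and $n$ is large.

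\subsection{Bounds on the total variation}
Near vacuum, $\mathcal L$ is not bounded uniformly in $n$. Following Nishida~\cite{Ni}, we count only shocks. To a jump of $(s,\s)$ we associate
\[
S=\sum_{i=1,2}\big(|\eps_i|-H(\eps_i)\big),
\]
with $\eps_i$ from \eqref{RP}. This is a Lipschitz function of the jump, and it vanishes when $[s]\ge0\ge[\s]$. For a single shock, $[s]_-+[\s]_+=2|H(\eps)|$. Hence
\begin{equation}\label{S}
C^{-1}S\le[s]_-+[\s]_+\le2S .
\end{equation}

Fix $R$. Let $\mathcal F(t)$ be the sum of $S+|[a]|+|[b]|$ over the jumps in $r_1<r<R-t$. No jump enters this interval. Interactions preserve $\sum H(\eps)$ and do not increase $\sum|\eps|$. So $\mathcal F$ does not increase inside a strip.

For a bounded function, $\tv f\le\operatorname{osc}f+2\Var^\mp f$ with either sign. Apply this to $\tanh\phi$ and to the positive powers of $e^s$ and $e^\s$. By \eqref{S}, these functions have variation at most $C(1+\mathcal F)$. The same then holds for $P,Q,Z$ and $\mathcal G$. Therefore Step 3 increases $\mathcal F$ by at most $C\DT(1+\mathcal F)$, and
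\[
1+\mathcal F(t)\le e^{CT_0}\big(1+\mathcal F(0)\big).
\]
By \eqref{S}, the right side is bounded uniformly in $n$.

\subsection{Convergence of approximate solutions}
The speeds and $\mathcal G$ are bounded. Hence $(e^s,e^\s,a,b)$ changes by $O(|t-t'|+\DT)$ in $L^1(r_1,R)$ between the times $t$ and $t'$. By Helly's theorem, a subsequence converges in $L^1_{loc}$ for every $t$. The bounds on the one-sided variations pass to the limit.

Let $(A,B)$ be one of the entropy pairs. The jumps of $a,b$ lie on lines $v=\mathrm{const}$, and $A$ does not depend on $a,b$. So they do not contribute to $\Div(A,B)$. A physical front contributes $2(\tau[A]-[B])/(d+\tau)$ per unit time. For a shock this is nonpositive by Lemma~\ref{lem:entropy}, and it is zero for $(P,Z)$ and $(Z,Q)$. For a rarefaction front it is $O(\eps^2)$. A non-physical front contributes $O(|\eps|)$. By \eqref{param} and \eqref{NP}, the last two contributions add up to $O(1/n)$.

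Step 3 changes the density $U$ by $\DT\,\nabla_YU\cdot\mathcal G+O(\DT^2)$, and $\nabla_YU\cdot\mathcal G$ is the right side of \eqref{entropy}. This right side, $U$ and $F$ are continuous functions of $(e^s,e^\s,a,b)$ up to vacuum. We can therefore pass to the limit and obtain \eqref{A}, \eqref{B} and \eqref{entropy}. Equations \eqref{C} follow in the same way. This proves Proposition~\ref{prop:local}.

\section{Proof of Theorem~\ref{Th1}}\label{S4}

The estimates of the next three subsections hold for every entropy solution. Their constants do not depend on its time of existence.

\subsection{The exterior region}
Since $r_H$ is nondecreasing, $\EE_v$ is an interval with right endpoint $r=v$. By \eqref{C}, $m\le M$ and $b\le1$. The derivative of $m$ along a time slice is
\begin{equation}\label{slice}
m_r+m_v=\tfrac14\big(bQ+2Z+a(2-ab)P\big),
\end{equation}
which is nonnegative as long as $a\le1$. Starting from $m=r_H/2$, we obtain
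\begin{equation}\label{basic}
\frac{r_0}2\le m\le M,\qquad 0<a<1,\qquad r_H\le2M,\qquad \int_{\EE_v}Z\,dr\le2M .
\end{equation}
For $r\ge4M$ we have $a\ge1/2$ and $P\le4m_r$. Hence
\begin{equation}\label{bfar}
b\ge e^{-4M/r}\qquad\text{for }r\ge4M .
\end{equation}
The next lemma says that the horizon is absorbing.

\begin{lemma}\label{lem:flux}
Let $A,B\ge0$ and $\Sigma$ be bounded on bounded sets, with $\Div(A,B)\le\Sigma$. Suppose that $A,B$ attain initial values in $L^1_{loc}$. For a.e. $t_1$ and $v_1<v_2$, on $\Omega=\EE\cap\{v_1<v<v_2,\ t<t_1\}$,
\[
\int_{v=v_2}2A\,dr+\int_{t=t_1}U\,dr\le\int_{v=v_1}2A\,dr+\int_{t=0}U\,dr+\iint_\Omega\Sigma .
\]
The line integrals are taken over the corresponding sides of $\Omega$.
\end{lemma}
\begin{proof}
Let $r_H^j(t)$ be the average of $r_H$ over $[t,t+1/j]$. Use the cutoff $f=\min\{1,(r-r_H^j(t))_+/\epsilon\}$. It is nonincreasing in $t$ and $U\ge0$, so the term with its time derivative can be dropped. Let $j\to\infty$. The remaining error is the integral of $F/\epsilon$ over $\{r_H<r<r_H+\epsilon\}$. There $F\le abA\le C\epsilon$, so the error is at most $C\epsilon$.
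\end{proof}

\subsection{A monotone current}\label{S4.2}
Consider
\[
\JJ_0=(Z+aP,\ Q+aZ),\qquad \JJ_1=(P,Z),\qquad \JJ_2=a^{-1}(Z,Q)=a^{-1}\JJ_0-\JJ_1 .
\]
By \eqref{C} and \eqref{D}, $\JJ_0$ has $2A=4m_r$ and $F=-4m_v$. Thus, for a smooth function $w(m,r)$,
\begin{equation}\label{Kodama}
\Div(w\JJ_0)=-b\,(Q-a^2P)\,\frac{\partial w}{\partial r}\Big|_m .
\end{equation}
Taking $w=1/a$ and using \eqref{A}, we find
\begin{equation}\label{J2}
\Div\JJ_2=\frac br\Big(\frac{1-a}{a^2}\,Q-\gamma Z\Big).
\end{equation}
No term quadratic in the fluid appears in \eqref{A}, \eqref{Kodama} or \eqref{J2}. This is the reason why large data can be treated.

Fix $\kappa=8/\nu$. The first part of our current is
\[
\JJ_{\rm near}=r^{-\kappa}\JJ_1+w\JJ_0,\qquad
w=-\frac\kappa2\int_r^\infty\frac{dx}{x^{\kappa+1}\alpha(m,x)},
\]
where $\alpha(m,r)=1-2(\kappa-1)m/(\kappa r)$. In $\EE$ we have $\kappa\alpha=1+(\kappa-1)a$. Hence $\max\{a,1/\kappa\}\le\alpha\le1$ and $|w|\le\frac\kappa2r^{-\kappa}$. Using $2N=2\sqrt{PQ}\le\alpha P+Q/\alpha$, we get
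\begin{align}
\frac{r^{\kappa+1}}b\Div\JJ_{\rm near}
&=-\kappa\alpha P+\big(\kappa-(\kappa-2)\lambda\big)N-\frac\kappa{2\alpha}(Q-a^2P)\notag\\
&\le-\frac{(\kappa-2)\lambda}2\Big(\alpha P+\frac Q\alpha\Big)\le-\frac\lambda4(P+Q).\label{near}
\end{align}

For the second part, let $\ell=12M/\lambda$ and
\begin{gather*}
\JJ_{\rm far}=f_0\JJ_0+f_2\JJ_2,\\
f_0=\min\{1,(\ell/r)^\kappa\},\qquad f_2=2(1-f_0)+\lambda(1-\ell/r)_+ .
\end{gather*}
Its divergence vanishes for $r<\ell$. For $r>\ell$,
\begin{align*}
\frac rb\Div\JJ_{\rm far}={}&-\kappa f_0\Big(a^2P-2Z+\Big(\frac2a-1\Big)Q\Big)\\
&+\frac{\lambda\ell}r\Big(Z-\frac Qa\Big)+f_2\Big(\frac{1-a}{a^2}Q-\gamma Z\Big).
\end{align*}
There $a^2\ge1-\lambda/3$ and $f_2(1-a)/a\le12M/r=\lambda\ell/r$. Since $2Z\le\nu(P+Q)$, we obtain
\begin{equation}\label{far}
\frac rb\Div\JJ_{\rm far}\le-\frac{\kappa\lambda}2f_0(P+Q)-\Big(\gamma f_2-\frac{\lambda\ell}r\Big)Z\le0 .
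\end{equation}
The last inequality follows from $P+Q\ge2Z$ and $\kappa\lambda f_0+\gamma f_2\ge4\lambda$.

Finally, set
\[
\JJ=(A,B)=\JJ_{\rm far}+\kappa^{-1}r_0^\kappa\JJ_{\rm near}.
\]
The coefficient of $\JJ_0$ in $\JJ$ lies between $f_0/2$ and $f_0$. Therefore
\begin{equation}\label{AB}
\frac{r_0^\kappa}{\kappa r^\kappa}P+\frac Z2\le A\le2f_0P+\Big(f_0+\frac{f_2}a\Big)Z,\qquad
\frac Q2\le B\le C(Q+Z).
\end{equation}
Apply Lemma~\ref{lem:flux} with $\Sigma=0$ and $v_1<r_0$. By \eqref{size}, $\int_{\EE_v}r^{-\kappa}P\,dr\le C$. Now \eqref{C} and \eqref{bfar} bound $b$ from below, while \eqref{Gamma} and \eqref{basic} bound $\Gamma$:
\begin{equation}\label{bG}
b\ge b_*>0,\qquad |\Gamma|\le Cr^{-2}\qquad\text{in }\EE .
\end{equation}

\subsection{A comparison principle}
Let $\Phi,\Psi$ be Lipschitz on bounded sets. We look for the bounds
\begin{equation}\label{bound}
s\le\Phi+\ln b,\qquad \s\le\Psi-\ln b\qquad\text{a.e. on }\{\rho>0\}.
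\end{equation}
The terms $\pm\ln b$ remove $P$ and $Z$ from the sources in \eqref{char}. Indeed, $rL\ln b=-P$ and $r\Lb\ln b=2r\Gamma/b-(1-a-Z)$. With
\[
D=2r\Gamma/b-\gamma a,
\]
we find
\begin{align*}
E_1&:=r(\Lb+\om\theta L)(\Phi+\ln b)-g_1
=r(\Lb+\om\theta L)\Phi+\tfrac\lambda\om(a-\om\theta)+D,\\
E_2&:=r(\om\Lb+\theta L)(\Psi-\ln b)-g_2
=r(\om\Lb+\theta L)\Psi+\lambda\om(\theta-\om a)-\om D .
\end{align*}
Let $\bar\theta=b^{-2}e^{\Psi-\Phi}$. This is the value of $\theta$ when both bounds in \eqref{bound} are equalities.

\begin{lemma}\label{lem:comp}
Suppose that, a.e. in $\EE\cap\{v>v_1\}$,
\[
E_1\ge0\ \text{ whenever }\theta\le\om^{-1/4}\bar\theta,\qquad
E_2\ge0\ \text{ whenever }\theta\ge\om^{1/4}\bar\theta .
\]
If \eqref{bound} holds at $t=0$ and in $\EE\cap\{v<v_1+1\}$, then it holds in $\EE$.
\end{lemma}
\begin{proof}
We work in a bounded region $\{v<v_2\}$. Let $k\to\infty$ along a sequence in \eqref{kl}, so that $l$ stays bounded. The pair $(l+1,k-1)$ also satisfies \eqref{kl}, with $1/\beta$ in place of $\beta$. Put $x=s-\Phi-\ln b$, $y=\s-\Psi+\ln b$ and
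\[
A_1=e^{kx+ly},\qquad A_2=e^{(l+1)x+(k-1)y}.
\]
These are entropies multiplied by Lipschitz weights. Note that $k\beta=\om k+\beta$ and $(k-1)/\beta=(k-1)/\om-1/\beta$. Hence \eqref{entropy} gives
\begin{align*}
\Div(A_1,\beta\theta A_1)&\le\frac br\big(-kE_1+C(1+\theta)\big)A_1,\\
\Div(A_2,\beta^{-1}\theta A_2)&\le\frac br\Big(-\frac{k-1}\om E_2+C(1+\theta)\Big)A_2,
\end{align*}
with $C$ independent of $k$.

We have $A_1/A_2=(\bar\theta/\theta)^{k-l-1}$. Where $E_1<0$, this ratio is at most $\om^{(k-l-1)/4}$, and so $k|E_1|A_1\le C(1+\theta)A_2$. The case $E_2<0$ is symmetric. The sum of the two currents therefore has divergence at most $CU$, where $U$ is its density.

Where $x,y\le0$, both currents are bounded independently of $k$, because $\theta=\bar\theta e^{y-x}$. Apply Lemma~\ref{lem:flux}, starting from an advanced time in $(v_1,v_1+1)$, and then Gronwall's inequality. This bounds $\iint(A_1+A_2)$ independently of $k$. Letting $k\to\infty$ gives $x,y\le0$ a.e. on $\{\rho>0\}$.
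\end{proof}

We have $\Lb t\ge1$ and $Lt=1$, and $D$ is bounded by \eqref{bG}. So the lemma applies to $\Phi=\Psi=C(1+t)$, with $C$ large and $v_1=r_0-1$. This gives
\begin{equation}\label{linear}
s,\ \s\le C(1+t)\qquad\text{a.e. on }\{\rho>0\}.
\end{equation}

\subsection{Conclusion: Proof of Theorem~\ref{Th1}}
Set $(s,\s)=(-\infty,0)$ to the left of $I_0$ and $(s,\s)=(0,-\infty)$ to its right. The data then satisfy the assumptions of Proposition~\ref{prop:local}.

Suppose that an entropy solution has been built on $[0,t_i]$ by finitely many applications of that proposition. By \eqref{bG} and continuity in time, \eqref{linear} allows us to take $\Theta=C(1+t_i)$ at $t=t_i$. Here we truncate $s,\s$ from above at $\Theta$. This affects only vacuum points and does not increase the one-sided variations. We continue the solution on $r>r_H(t_i)$ up to the time $t_{i+1}=t_i+T_0$.

By Lemma~\ref{lem:constraint}, the metric is Lipschitz on bounded sets and \eqref{D}, \eqref{E} hold. From \eqref{D} we get $a_v\le Ca^2$. Thus, at fixed $r$, the condition $a\le0$ persists in time, in particular at $r=r_H(t_i)$. On the other hand, integrating \eqref{C} inward from $t=0$ shows that $m\le M$ and $a>0$ as long as $r>2M$. Therefore
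\[
r_H(t)=\max\{r\ge r_H(t_i):\ a\le0\text{ at }(t,r)\}
\]
is well defined and nondecreasing. The restriction to $r>r_H(t)$ is an entropy solution on $[0,t_{i+1}]$. The steps $T_0$ are bounded below while $t_i$ is bounded, so $t_i\to\infty$. \qed

\section{Time-asymptotic relaxation}\label{S5}

\subsection{Decay estimates for the metric}\label{S5.1}
If $\rho_0=0$ for $r\ge r_1$, where $r_1>2M$, then
\begin{equation}\label{support}
\rho=0\qquad\text{for }2r\ge v+r_1 .
\end{equation}
Indeed, $m_v+\frac12m_r=\frac14(bQ+Z+a(1-ab)P)\ge0$. Since $m\le M$, we have $m=M$ in this region, and \eqref{C} gives $\rho=0$.

Fix $0<\delta<\delta_*$. Put $\gamma'=\delta$ if the support is bounded, and $\gamma'=2\delta$ otherwise. Then $\gamma'<\gamma$. By \eqref{support}, or by $v\ge r$ in the second case, we have for large $v_0$
\[
\frac{2\delta}{v+v_0}\le\frac{\gamma'}r\qquad\text{on }\{\rho>0\}.
\]
Now compare \eqref{far} with \eqref{AB}. We have $\kappa\lambda/2=2\gamma$. As $r\to\infty$, we also have $a,b\to1$, $f_0\to0$ and $f_2\to2+\lambda$, uniformly in $v$. Hence, for every large $R$,
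\[
\Div\JJ\le-\gamma'A/r\qquad\text{for }r\ge R .
\]
For $r\le R$, \eqref{near} and \eqref{bG} give $\Div\JJ\le-2c(P+Q)$ for some $c=c(R)>0$. After increasing $v_0$, we conclude that
\begin{align*}
\Div\big((v+v_0)^\delta\JJ\big)&=(v+v_0)^\delta\Big(\Div\JJ+\frac{2\delta A}{v+v_0}\Big)\\
&\le-c\,(v+v_0)^\delta(P+Q)\mathbf 1_{\{r\le R\}} .
\end{align*}
The initial integral is finite, by \eqref{size} and the definition of $\delta_*$. So Lemma~\ref{lem:flux} yields, for a.e. $v$ and $t$,
\begin{gather}
\int_{\EE_v}(Z+r^{-\kappa}P)\,dr\le Cv^{-\delta},\qquad
\iint_{\EE\cap\{r\le R\}}v^\delta(P+Q)\le C,\label{decay1}\\
\int_{r_H(t)}^\infty(Z+Q)\,dr\le C(1+t)^{-\delta}.\label{decay2}
\end{gather}

The first bound contains \eqref{rate2}. By \eqref{C}, it also shows that $m$ and $\ln b$ oscillate by $O(v^{-\delta})$ on $\EE_v\cap\{r\le R\}$. By the second bound and \eqref{D}, $\int v^\delta|m_v|\,dv$ is finite along some line $r=R'\in(2M,R)$. On that line $m=M_\infty+O(v^{-\delta})$ for some constant $M_\infty$. This proves part (a) of Theorem~\ref{Th2}. Part (b) follows from (a), \eqref{basic} and \eqref{bfar}, by letting first $v$ and then $R$ tend to infinity.

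Write $a_\infty=1-2M_\infty/r$. By \eqref{Gamma}, \eqref{bG} and the convergence just proved,
\begin{equation}\label{conv}
|a-a_\infty|+\Big|\frac{2r\Gamma}b-\frac{2M_\infty}r\Big|\le\min\Big\{\frac Cr,\ o(1)\Big\}
\qquad\text{as }v\to\infty,
\end{equation}
uniformly on $\EE_v$.

\subsection{Conclusion: Proof of Theorem~\ref{Th2}}
It remains to prove (c). We show that, for some $\eta=\eta(K)>0$,
\begin{equation}\label{sharp}
s,\ \s\le C+\lambda\om\ln r+\eta\ln(r/v)\qquad\text{a.e. on }\{\rho>0\}.
\end{equation}
This is enough. Indeed, $Ne^{2\mu|\phi|}=e^{2\mu\max\{s,\s\}}$ and $2\mu\lambda\om=2\om\sqrt K<1$. So \eqref{sharp} gives $\rho e^{2\mu|\phi|}\le Cr^{-1}(r/v)^{2\mu\eta}$, and (c) holds with $\delta'=\min\{1,2\mu\eta\}$.

\smallskip\noindent\textbf{Step 1: A stationary barrier.}
Let $a_*=1/(1+\gamma)$, and define $r_*$ by $a_\infty(r_*)=a_*$. This is the sonic radius of steady accretion~\cite{Mi}. By \eqref{conv}, $D$ converges uniformly to
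\[
D_\infty=1-a_\infty/a_* ,
\]
which is positive for $r<r_*$ and negative for $r>r_*$. For large $v$ we have $r\ge M_\infty$ on $\EE_v$, so we only consider such $r$.

Let $\Lambda\ge\gamma$ be large and $0<\epsilon\le\lambda\om$ be small. Set $y=(r_*/r)^\epsilon$ and
\[
(\Lambda_1,\Lambda_2)=\begin{cases}(\epsilon,\ \Lambda),&r<r_*,\\ (\gamma+\Lambda y,\ \epsilon),&r>r_* .\end{cases}
\]
Define $\Phi_0(r)$, $\Psi_0(r)$ and $\theta_*=e^{\Psi_0-\Phi_0}$ by
\[
r\Phi_0'=\Lambda_1-\lambda/\om,\qquad r\Psi_0'=\lambda\om-\Lambda_2,\qquad \theta_*(r_*)=a_* .
\]
Both $\Phi_0$ and $\Psi_0$ are bounded below on $[r_0,\infty)$, and both are at most $C+\lambda\om\ln r$. Moreover $r(\ln\theta_*)'=\gamma-\Lambda_1-\Lambda_2$. Hence $\theta_*\ge a_*$ for $r<r_*$ and $\theta_*\le a_*y$ for $r>r_*$, and $|r(\ln\theta_*)'|\le\Lambda+1$.

For this pair,
\[
E_1=\Lambda_1(a-\om\theta)+D,\qquad E_2=\Lambda_2(\theta-\om a)-\om D .
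\]
Since $b\to1$, it suffices to consider $E_1$ for $\theta\le\om^{-1/2}\theta_*$ and $E_2$ for $\theta\ge\om^{1/2}\theta_*$. We claim that on these ranges, for large $v$ and some $c_0=c_0(K)>0$,
\begin{equation}\label{margin}
E_2\ge c_0(1+\theta),\qquad
E_1\ge\begin{cases}c_0(1+\theta),&r<r_*,\\ y,&r>r_* .\end{cases}
\end{equation}

We first choose $\Lambda$. For $r>r_*$,
\[
E_1=\Lambda y(a-\om\theta)-\gamma\om\theta+2r\Gamma/b .
\]
Here $\om\theta\le\sqrt\om\,a_*y$. For large $v$, \eqref{conv} gives $a-\om\theta\ge\frac12(1-\sqrt\om)a_*$ and $2r\Gamma/b\ge-y$. So $E_1\ge y$ if $\Lambda$ is large.

In the other three cases the margin in \eqref{margin} is uniform, so we may replace $a,D$ by $a_\infty,D_\infty$. Consider $E_2$ for $r<r_*$. We have $\theta-\om a_\infty\ge(1-\sqrt\om)\theta$ and $\theta\ge\sqrt\om\,a_*$, while $D_\infty$ is bounded. Again a large $\Lambda$ is enough.

We then choose $\epsilon$. The remaining expressions are
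\[
\epsilon(a_\infty-\om\theta)+|D_\infty|\quad(r<r_*),\qquad
\epsilon(\theta-\om a_\infty)+\om|D_\infty|\quad(r>r_*).
\]
In a neighborhood of $r_*$ that does not depend on $\epsilon$, both brackets exceed a positive multiple of $1+\theta$. Outside it, $|D_\infty|$ is bounded below. There, $\theta$ and the bracket are bounded in the first expression, and the second bracket is at least $\theta-1$. So \eqref{margin} holds for small $\epsilon$. All limiting expressions are functions of $r/M_\infty$, so $\Lambda,\epsilon,c_0$ depend only on $K$.

\smallskip\noindent\textbf{Step 2: Decay in time.}
Let $\zeta=\ln\min\{1,4r/v\}$, $\eta=\min\{c_0,1/3\}$, and
\[
\Phi=C_0+\Phi_0+\eta\zeta,\qquad \Psi=C_0+\Psi_0+\eta\zeta .
\]
This does not change $\bar\theta$. When $b\ge1/2$, we have $r\Lb\zeta\ge-(1-a)$ and $rL\zeta\ge-1$. Thus $E_2$ decreases by at most $\eta(1+\theta)$, and $E_1$ by at most $\eta(1-a+\om\theta)$. For $r>r_*$ and large $v$, the latter is at most $3\eta y$, by \eqref{conv}.

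By \eqref{margin}, the sign conditions of Lemma~\ref{lem:comp} hold for $v>v_1$, if $v_1$ is large. We have $\zeta=0$ at $t=0$, and $s,\s$ are bounded above there by \eqref{size}. So \eqref{bound} holds at $t=0$ and for $v<v_1+1$, if $C_0$ is large. The lemma and \eqref{bG} now give \eqref{sharp}. \qed

\subsection{Conclusion: Proof of Theorem~\ref{Th3}}\label{S5.3}
Outgoing cones are the solutions of $dr/dv=ab/2$. In the region $r\ge4M$ they satisfy $c\le dr/dv\le1/2$, so they reach infinity. The vector field is locally Lipschitz. Along almost every cone,
\begin{equation}\label{cone}
\frac{dm}{dv}=\frac b4(Q+aZ),\qquad\text{and hence}\qquad\int bZ\,dv\le8M .
\end{equation}
By continuity, $m$ is nondecreasing along every cone, and the Bondi mass $M_B$ exists. Since $m_r\ge0$, it does not increase from one cone to a later one. The Jacobian of the flow between two advanced times is
\[
\exp\int\tfrac12(ab)_r\,dv=\exp\int\frac b{2r}(1-a-Z)\,dv .
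\]
By \eqref{cone} and $1-a\le2M/r$, it lies between $1/e$ and $e$.

\smallskip\noindent\textbf{The case $K>1/5$.}
Here $\gamma>1$, so \eqref{decay2} holds for some $\delta>1$. Hence $\iint_\EE(Q+Z)$ is finite. Let $M_B(z)$ be the Bondi mass of the cone that leaves $r=4M$ at $v=z$. By \eqref{cone} and the Jacobian bound,
\[
\int_{4M}^\infty\big(M_B(z)-m(z,4M)\big)\,dz\le C\iint_\EE(Q+Z)<\infty .
\]
The integrand converges to $\lim M_B-M_\infty$, so this limit is zero.

\smallskip\noindent\textbf{The case $K\le1/5$.}
For the moment let $K$ be arbitrary, and suppose that some cone $\mathcal C$ has $M_B<M$. Take $v_1$ so large that $\mathcal C$ lies in $r\ge4M$ for $v\ge v_1$, and that $m_0(v_1)=M$. On the cone $\mathcal C'$ issuing from $(t,r)=(0,v_1)$ we have $m=M$. For $v\ge v_1$, let $I_v\subset\EE_v$ be the interval between the two cones. The Jacobian bound and \eqref{cone} give
\begin{equation}\label{finite}
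|I_v|\le C,\qquad \int_{v_1}^\infty\!\!\int_{I_v}Z\,dr\,dv<\infty .
\end{equation}
On the other hand, \eqref{C} gives $\int_{I_v}(Z+P)\,dr\ge2(M-M_B)$. By \eqref{sharp} and the identity $2\mu\lambda\om/(\mu-1)=\gamma$,
\[
Z=\nu P^{\mu/(\mu-1)}e^{-2\mu s/(\mu-1)}\ge c\,v^{-\gamma}P^{\mu/(\mu-1)} .
\]
For each $v$, one of $\int_{I_v}Z$ and $\int_{I_v}P$ is at least $M-M_B$. In the second case we use Jensen's inequality. In both cases,
\begin{equation}\label{lower}
\int_{I_v}Z\,dr\ge c\,v^{-\gamma}\qquad\text{for a.e. }v\ge v_1 .
\end{equation}
If $K\le1/5$, then $\gamma\le1$, and \eqref{lower} contradicts \eqref{finite}. \qed

\smallskip
We finally justify Remark~\ref{rem}. If $K>1/5$ and $M_\infty<M$, some cone has $M_B<M$, and \eqref{lower} is the asserted lower bound. To produce data with $M_\infty<M$, consider
\[
\JJ_0-\JJ_{\rm far}=(1-f_0)\JJ_0-f_2\JJ_2 .
\]
This current vanishes for $r\le\ell$ and has nonnegative divergence, by \eqref{far}. The integral of its density over a time slice is therefore nondecreasing. By \eqref{slice}, it is at most $4(M-m|_{r=\ell})$. Take a nontrivial shell initially supported in $r\ge2\ell$, with $\phi_0$ large and positive. Then $P$ dominates $Z+Q$, so the initial integral is positive. Hence $M_\infty<M$.

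\appendix
\section{Proof of technical Lemmas}

\subsection{Proof of Lemma~\ref{lem:constraint}}\label{app1}
Suppose that $f_v+F_r=\Sigma$, where $f,F,\Sigma$ are bounded on bounded sets and $f-F$ attains an initial value. Integration over the trapezoids $\{v_1<v<v_2,\ r<x<v\}$ shows that $I=\int_r^vf\,dx$ is Lipschitz on bounded sets, with
\[
I_v=(f-F)|_{t=0}+F(v,r)+\int_r^v\Sigma\,dx .
\]
By \eqref{A}, this applies to
\[
f=\frac Pr,\qquad F=\frac b{2r}(aP-Z),\qquad \Sigma=\frac b{2r^2}(Z-P+2\lambda N).
\]
Here $I=-\ln b$, so $\ln b$ is Lipschitz. By \eqref{C},
\[
\Big(\frac{b(1-a)}{2r}\Big)_r=\frac b{2r^2}\big(P+Z-2(1-a)\big).
\]
Combining the two formulas gives \eqref{Gamma}, and hence \eqref{E}. The first term of \eqref{Gamma} is the initial value of $(1-a-(2-a)P-Z)/2r$ at $r=v$. It is $O(v^{-2})$ by \eqref{size}.

Next, multiply \eqref{B} by the Lipschitz function $b$ and apply the same argument to $f=bZ$. Since $(rab)_r=b(1-Z)$, the function $a$ is Lipschitz too.

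We may now add $a$ times \eqref{A} to \eqref{B}. With $X=m_v-\frac b4(Q-a^2P)$, the result is $X_r=-PX/r$. Hence $bX=j(v)$ for some function $j$, and \eqref{slice} holds with the extra term $j(v)/b$ on the right. Let $t\to0$ in this identity, in the sense of distributions in $r$. By \eqref{constraint}, $j=0$. This is \eqref{D}. \qed

\subsection{Proof of Lemma~\ref{lem:inter}}\label{app2}
For either family, \eqref{RP} gives
\[
\eps=\alpha+\alpha'+e,\qquad H(e)+H(\eps)=H(\alpha)+H(\alpha').
\]
We show that
\begin{equation}\label{key}
x+|e|\le\mu(x-|e|)\qquad\text{for }x=|\alpha|\text{ and }x=|\alpha'| .
\end{equation}
This is equivalent to $|e|\le\om^2x$. It implies the second inequality in \eqref{inter}, because $\xi^2\om^2\le1$.

\smallskip\noindent\emph{Two shocks.}
By concavity, $H(\alpha+\alpha')\le H(\alpha)+H(\alpha')$, so $e\ge0$. Then $H(\alpha)-H(\eps)=e-H(\alpha')\ge e+|\alpha'|$. Thus $\eps<\alpha$, and $H'\le\mu$ gives \eqref{key} for $|\alpha'|$. The case of $|\alpha|$ is symmetric. Since $|\eps|=|\alpha|+|\alpha'|-e$, the first relation in \eqref{inter} is an equality.

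\smallskip\noindent\emph{A shock and a rarefaction.}
Let $\alpha<0<\alpha'$. Since $H(\alpha+\alpha')\ge H(\alpha)+\alpha'$, we have $e\le0$, and so $\eps\le\alpha'$. Moreover $H(\eps)-H(\alpha)=\alpha'-H(e)\ge\alpha'+|e|$, which gives \eqref{key} for $\alpha'$. Next, $H(\eps)\le\eps$ yields $H(e)-H(\alpha)\ge|\alpha|+|e|$, which gives \eqref{key} for $|\alpha|$. Finally, let $x=\min\{|\alpha|,\alpha'\}$. By subadditivity of $|\cdot|_\xi$,
\[
|\eps|_\xi+\xi|e|_\xi\le|\alpha|_\xi+|\alpha'|_\xi-(1+\xi)\big(x-\xi|e|\big),
\]
and $\xi|e|\le x$. \qed

\begin{thebibliography}{99}

\bibitem{ABCD} D. Amadori, P. Baiti, A. Corli and E. Dal Santo, Global weak solutions for a model of two-phase flow with a single interface, \emph{J. Evol. Equ.} 15 (2015).

\bibitem{AC} D. Amadori and C. Christoforou, $BV$ solutions for a hydrodynamic model of flocking-type with all-to-all interaction kernel, arXiv:2104.14573.

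\bibitem{ACo} D. Amadori and A. Corli, On a model of multiphase flow, \emph{SIAM J. Math. Anal.} 40 (2008).

\bibitem{AG} D. Amadori and G. Guerra, Global BV solutions and relaxation limit for a system of conservation laws, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 131 (2001).

\bibitem{An} H. Andr\'easson, Existence of steady states of the massless Einstein--Vlasov system surrounding a Schwarzschild black hole, \emph{Ann. Henri Poincar\'e} 22 (2021).

\bibitem{Br} A. Bressan, \emph{Hyperbolic Systems of Conservation Laws}, Oxford University Press, 2000.

\bibitem{BL} A. Y. Burtscher and P. G. LeFloch, The formation of trapped surfaces in spherically-symmetric Einstein--Euler spacetimes with bounded variation, \emph{J. Math. Pures Appl.} 102 (2014).

\bibitem{Ch} D. Christodoulou, A mathematical theory of gravitational collapse, \emph{Comm. Math. Phys.} 109 (1987).

\bibitem{Da} M. Dafermos, Spherically symmetric spacetimes with a trapped surface, \emph{Classical Quantum Gravity} 22 (2005).

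\bibitem{DHRT} M. Dafermos, G. Holzegel, I. Rodnianski and M. Taylor, The non-linear stability of the Schwarzschild family of black holes, arXiv:2104.08222.

\bibitem{DR1} M. Dafermos and I. Rodnianski, A proof of Price's law for the collapse of a self-gravitating scalar field, \emph{Invent. Math.} 162 (2005).

\bibitem{DR2} M. Dafermos and I. Rodnianski, The red-shift effect and radiation decay on black hole spacetimes, \emph{Comm. Pure Appl. Math.} 62 (2009).

\bibitem{DR3} M. Dafermos and I. Rodnianski, A new physical-space approach to decay for the wave equation with applications to black hole spacetimes, in \emph{XVIth International Congress on Mathematical Physics}, World Scientific, 2010.

\bibitem{Eo} S. Eo, Nonlinear phase mixing in Einstein--Vlasov system near Schwarzschild spacetime, arXiv:2609.13394.

\bibitem{GT} J. Groah and B. Temple, Shock-wave solutions of the Einstein equations with perfect fluid sources, \emph{Mem. Amer. Math. Soc.} 172 (2004).

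\bibitem{Lax} P. D. Lax, Shock waves and entropy, in \emph{Contributions to Nonlinear Functional Analysis}, Academic Press, 1971.

\bibitem{LL} B. Le Floch and P. G. LeFloch, Stability and instability of torus-symmetric Einstein spacetimes with square-integrable connection, arXiv:2605.31585.

\bibitem{LX} P. G. LeFloch and S. Xiang, Weakly regular fluid flows with bounded variation on a Schwarzschild background, arXiv:1512.08253.

\bibitem{LMW} Y. Liu, S. Miao and C. Wei, On classification of dynamics for dust fluid under spherical symmetry in Schwarzschild spacetime, arXiv:2606.28375.

\bibitem{Mi} F. C. Michel, Accretion of matter by condensed objects, \emph{Astrophys. Space Sci.} 15 (1972).

\bibitem{Ni} T. Nishida, Global solution for an initial boundary value problem of a quasilinear hyperbolic system, \emph{Proc. Japan Acad.} 44 (1968).

\bibitem{PSN} T. Piran, A. Shemi and R. Narayan, Hydrodynamics of relativistic fireballs, \emph{Mon. Not. R. Astron. Soc.} 263 (1993).

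\bibitem{ST} J. Smoller and B. Temple, Global solutions of the relativistic Euler equations, \emph{Comm. Math. Phys.} 156 (1993).

\bibitem{Tr} L. Tresoldi, Nonlinear stability of Schwarzschild black holes for the Einstein--massless Dirac system in spherical symmetry, arXiv:2611.03708.

\bibitem{Ts} N. Tsuge, Global $L^\infty$ solutions of the compressible Euler equations with spherical symmetry, \emph{J. Math. Kyoto Univ.} 46 (2006).

\bibitem{VR} R. Velozo Ruiz, \emph{Linear and Non-linear Collisionless Many-particle Systems}, PhD thesis, University of Cambridge.

\end{thebibliography}

\end{document}
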